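\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bp}{\mathbf p}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\nd}{\textnormal{d}}
\DeclareMathOperator{\sgn}{sign}

\begin{document}

\title{Real Plane Curves of Every Degree and Genus\\ through Generic Real Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
An irreducible complex plane curve of degree~$d$ and genus~$g$ can be drawn through $3d-1+g$ general points and through no more. For $g=0$, the positivity of Welschinger's invariants shows that the curve can be chosen real whenever the points are real. Welschinger's count is not invariant in positive genus. We show that the real and complex interpolation numbers nevertheless differ by at most two in every degree and genus: each generic collection of $3d-3+g$ real points lies on a real irreducible nodal curve of degree~$d$ and genus~$g$. If $d$ is even, the same holds for $3d-2+g$ points. The proof rests on an argument of Borsuk-Ulam type in real Severi varieties and uses no enumerative invariant of positive genus.
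\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

The irreducible plane curves of degree~$d$ and geometric genus~$g$, with $0\le g\le\binom{d-1}{2}$, form a variety of dimension $3d-1+g$ whose general element is nodal. Consequently,
\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item such a curve passes through $3d-1+g$ general points of~$\C\PP^2$,
\item the number of such curves is finite and independent of the points;
\end{enumerate}
see Theorem~\ref{C_thm}. If the points are real, the number of real curves among the solutions depends on their position. The first question about this number is whether it can be zero.

For $g=0$, this question is raised in~\cite{DK} and answered there for cubics. Welschinger~\cite{Wel} showed that a signed count of real rational curves is independent of the points. Itenberg, Kharlamov, and Shustin~\cite{IKS1} deduced from Mikhalkin's correspondence theorem~\cite{Mik} that this count is positive. Thus every generic collection of $3d-1$ real points lies on a real rational curve of degree~$d$. We prove for all~$d$ and~$g$ that
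\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item every generic collection of $3d-3+g$ points of~$\R\PP^2$ lies on a real irreducible nodal curve of degree~$d$ and genus~$g$,
\item so does every generic collection of $3d-2+g$ points if $d$ is even;
\end{enumerate}
see Theorem~\ref{R_thm}. In particular, the least degree of a real curve of genus~$g$ through generic real points exceeds the least degree of a complex one by at most~1, wherever the points are. Theorem~\ref{R_thm} also completes each collection as in~(R1) by two real points so that the resulting finite problem has many real solutions. For fixed~$g$, their number is at least $\exp(3d\log d-O(d))$.

Existence statements of this kind are a principal application of real Gromov-Witten theory. In genus~0, its invariants are computed from relations on the moduli spaces of real rational curves; for curves with conjugate marked points, all relations in rational cohomology are determined in~\cite{CGZ}. Much less is available for plane curves of positive genus, where Welschinger's count depends on the points \cite[Section~6.2]{IKS3}. The invariants of~\cite{GZ} require a target of odd complex dimension, and those of~\cite{Sol} fix the complex structure of the domain. The genus~$g$ invariants of~\cite{Sh} require a real locus with at least $g+1$ components. Tropical methods \cite{Mik,IM,SS} count real plane curves of any genus, but only for configurations near the tropical limit. We are not aware of a published bound, independent of~$d$ and~$g$, on the number of points lost in passing from~$\C$ to~$\R$.

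The proof has two parts. The first concerns curves with few nodes. A real linear system is a real projective space, and so carries a nonzero mod~2 fundamental class. We single out one of the two equations~$\pm f$ of a real curve, up to positive scale, using the real locus of its normalization and a few marked points. Cutting a cycle of curves along the locus where this choice jumps leaves a nonzero cycle of one dimension less. The choice jumps when the genus drops, and also when a node passes through a marked point. Proposition~\ref{sign_prp} arranges for the jumps of the second kind to cancel in pairs, so that each cut creates a node. The cutting operation is the standard inductive step in homological proofs of the Borsuk-Ulam theorem; families of cycles carrying the same classes are studied in~\cite{Guth}. Forcing a single node by a topological argument goes back to the treatment of pencils of cubics in~\cite{DK}.

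In the second part, we observe that a genus~$g$ curve of the smallest possible degree has few nodes. We join such a curve to a real rational curve through the remaining points by smoothing one intersection point, as in Brusotti's theorem~\cite{Br}. This intersection point must be real. Making it a marked point costs two conditions. Finding it elsewhere costs only one.

Our results stop short of the extremal problem: we do not decide whether all $3d-1+g$ points can always be prescribed. Table~\ref{defect_tbl} shows the number of points given up in low degrees.

\begin{table}[ht]
\centering
\begin{tabular}{||c||c|c|c|c|c|c||}
\hline\hline
$d$ & 3 & 4 & 5 & 6 & 7 & 8\\
\hline
$g=1$ & 0 & 1 & 2 & 1 & 2 & 1\\
\hline
$2\le g\le3$ & & 0 & 1 & 1 & 1 & 1\\
\hline
$4\le g\le6$ & & & 0 & 1 & 2 & 1\\
\hline
$7\le g\le10$ & & & & 0 & 1 & 1\\
\hline\hline
\end{tabular}
\caption{Upper bounds on the difference between the complex and real interpolation numbers given by Theorem~\ref{R_thm} and Proposition~\ref{cycle_prp}.}
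\label{defect_tbl}
\end{table}

Section~\ref{C_subs} collects the facts about complex Severi varieties that we need, and Section~\ref{R_subs} states the main theorem. Curves with few nodes are produced in Section~\ref{cycle_sec}. They are joined to rational curves in Section~\ref{glue_sec}.

\section{Interpolation by plane curves}
\label{thm_sec}

For $d\in\Z^+$, let $\PP_d$ be the projective space of complex plane curves of degree~$d$ and
$$g_d=\binom{d-1}{2},\qquad N_d=\dim\PP_d=3d-1+g_d.$$
We call a curve \textsf{integral} if it is reduced and irreducible over~$\C$; its \textsf{genus} is the genus of its normalization. For $k\ge0$, define
\begin{gather*}
V_d^k=\big\{\text{reduced curves with exactly $k$ singular points, all of them nodes}\big\}\subset\PP_d,\\
E_d^k=\big\{\text{integral curves of genus $g_d-k$}\big\}\subset\PP_d.
\end{gather*}
For $X\subset\PP_d$, we denote by $\ov{X}$ its closure and by $\R X$ the set of its real elements. For a tuple $\bp=(p_1,\ldots,p_m)$ of points, $\Lambda_d(\bp)\subset\PP_d$ is the linear system of curves through them. A statement holds for \textsf{generic} tuples if it holds outside a proper algebraic subset of~$(\C\PP^2)^m$. The generic real tuples thus form a dense open subset of~$(\R\PP^2)^m$.

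\subsection{The complex case}
\label{C_subs}

Near a given curve~$C$, we represent curves by polynomials~$f$ on an affine chart containing all points under discussion, normalized by one linear condition. The chart and the condition are taken to be real if $C$ is real. We use three classical facts.

\begin{enumerate}[label=(S\arabic*),leftmargin=*]

\item\label{S1} (Severi, Brusotti~\cite{Br}) Let $C\in V_d^k$. For each node~$x$ of~$C$, a nearby polynomial~$f$ has a unique critical point near~$x$. Let $\phi_x(f)$ be the critical value. The $k$ analytic functions~$\phi_x$ have independent differentials at~$C$. Every nearby curve is nodal, with one node for each~$x$ such that $\phi_x(f)=0$.

\item\label{S2} (Zariski, Arbarello-Cornalba; see \cite[Theorem~B]{DS}) For $0\le k\le g_d$, the set~$E_d^k$ is nonempty and locally closed of pure dimension $N_d-k$. The nodal curves are dense in it. The genus of integral curves does not increase under specialization.

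\item\label{S3} (Teissier; see \cite[Theorem~1.5]{DS}) If $T$ is a smooth curve and $T\to E_d^k$ is a morphism, the normalization of the induced family of plane curves is smooth over~$T$ and normalizes each fiber.

\end{enumerate}

The set $R_d\subset\PP_d$ of non-integral curves is the union of the images of the spaces $\PP_j\times\PP_{d-j}$ with $0<j<d$. Its codimension is at least $d-1$. A reducible nodal curve has at least $d-1$ nodes. Along with~\ref{S1} and~\ref{S2}, this gives
\begin{equation}\label{closure_e}
V_d^k\subset E_d^k\qquad\text{and}\qquad
\ov{V_d^k}\subset E_d^k\cup\ov{V_d^{k+1}}\cup R_d\qquad\text{if}\quad k\le d-3.
\end{equation}

\begin{thm}[classical]\label{C_thm}
If $0\le g\le g_d$, a generic $m$-tuple of points of~$\C\PP^2$ lies on an integral curve of degree~$d$ and genus~$g$ if and only if $m\le3d-1+g$. If equality holds, these curves are nodal, and their number is finite and independent of the tuple.
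\end{thm}

The next lemma records the general position properties that will be used below. It is applied to finitely many sets~$X$ and to all subtuples of a given tuple. A set of negative dimension is empty.

\begin{lmm}\label{gen_lmm}
Let $X\subset\PP_d$ be constructible and $\bp$ be a generic $m$-tuple.
\begin{enumerate}[label=(\arabic*),leftmargin=*]

\item\label{dim_it} The dimension of $X\cap\Lambda_d(\bp)$ is at most $\dim X-m$. If the curves in~$X$ are reduced, those in~$\Lambda_d(\bp)$ that are singular at $r$ of the points~$p_i$ form a set of dimension at most $\dim X-m-r$.

\item\label{sm_it} If $C\in\Lambda_d(\bp)$ is nodal and is smooth at every~$p_i$, then the functions~$\phi_x$ and~$f(p_i)$ of~$f$ have independent differentials at~$C$.

\item\label{nd_it} If $C\in\Lambda_d(\bp)$ is nodal, has a node at~$p_j$, and is smooth at the other points~$p_i$, then the functions~$\phi_x$ with $x\neq p_j$, all~$f(p_i)$, and the two components of~$\nd f(p_j)$ have independent differentials at~$C$.

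\end{enumerate}
\end{lmm}

\begin{proof}
The pairs $(C,\bp)$ with $C\in X\cap\Lambda_d(\bp)$ form a set of dimension $\dim X+m$. Requiring $r$ of the points to be singular points of a reduced curve lowers this bound by~$r$. Projecting to~$(\C\PP^2)^m$ gives~\ref{dim_it}.

Fix the number of nodes. The pairs $(C,\bp)$ as in~\ref{sm_it} form a subvariety of $\PP_d\times(\C\PP^2)^m$, locally defined by the listed functions. As functions of $(f,\bp)$, they have independent differentials by~\ref{S1} and because $\nd f(p_i)\neq0$. The same holds in~\ref{nd_it}: the Hessian at a node is nondegenerate, so the equation $\nd f(p_j)=0$ determines~$p_j$ and turns~$f(p_j)$ into the missing critical value. A generic~$\bp$ is a regular value of the projections of these smooth varieties to~$(\C\PP^2)^m$. The differentials therefore remain independent on $\PP_d\times\{\bp\}$.
\end{proof}

\subsection{The real case}
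\label{R_subs}

Let $W_d$ be Welschinger's invariant of~$\C\PP^2$ in degree~$d$ with real point constraints. The real analogue of Theorem~\ref{C_thm} in genus~0 is known.

\begin{thm}[\cite{Wel,Mik,IKS1,IKS2}]\label{W_thm}
Every generic $(3d-1)$-tuple of real points lies on at least~$W_d$ real integral curves of degree~$d$ and genus~$0$. Furthermore, $W_d>0$ and $\log W_d=3d\log d+O(d)$.
\end{thm}

For $g\in\Z^+$, let $e(g)$ be the smallest degree of a plane curve of genus~$g$. With $e=e(g)$, we have $e\ge3$ and $g_{e-1}<g\le g_e$. Thus,
\begin{equation}\label{few_e}
0\le g_e-g\le e-3.
\end{equation}

\begin{thm}\label{R_thm}
Let $1\le g\le g_d$, $n=3d-1+g$, and $e=e(g)$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]

\item\label{two_it} Every generic $(n-2)$-tuple of real points lies on a real integral nodal curve of degree~$d$ and genus~$g$.

\item\label{one_it} If $d$ or $e$ is even, the same holds for every generic $(n-1)$-tuple of real points.

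\item\label{many_it} Suppose $d>e$. For every generic $(n-2)$-tuple~$\bp$ of real points, there is a nonempty open set of pairs $(q,q')\in(\R\PP^2)^2$ such that the $n$-tuple $(\bp,q,q')$ lies on at least
$$\binom{n-3}{3(d-e)-2}\,W_{d-e}$$
real integral nodal curves of degree~$d$ and genus~$g$.

\end{enumerate}
\end{thm}

The case $d=e$ of this theorem follows from Proposition~\ref{cycle_prp} and~\eqref{few_e}. For $d>e$, claim~\ref{many_it} is established in Section~\ref{marked_subs} and implies~\ref{two_it}. Claim~\ref{one_it} is established in Section~\ref{unmarked_subs}.

\section{Cycles in real Severi varieties}
\label{cycle_sec}

All chains in this section have coefficients in~$\Z_2$. They are simplicial chains for semialgebraic triangulations of $\R\PP_d\approx\R\PP^{N_d}$. Such a triangulation can be chosen so that each of finitely many given semialgebraic sets is a union of open simplices \cite[Theorem~9.2.1]{BCR}. We identify a chain with the union of its closed simplices and pass to finer triangulations as needed. A cycle is \textsf{essential} if its class in $H_*(\R\PP_d;\Z_2)$ is nonzero.

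\begin{prp}\label{cycle_prp}
Let $0\le\delta\le d-3$ and $r\in\{0,1\}$. For every generic $(N_d-\delta-r)$-tuple~$\bp$ of real points, the real locus of $\ov{V_d^{\delta}}\cap\Lambda_d(\bp)$ contains an essential $r$-cycle. If $r=0$, then $\bp$ lies on a real integral curve with $\delta$~nodes and no other singularities.
\end{prp}

We prove this in Section~\ref{nodes_subs}, by applying Lemma~\ref{cut_lmm} to the signs provided by Proposition~\ref{sign_prp}. Throughout, $S_d$ denotes the unit sphere in the space of real forms of degree~$d$; it double covers~$\R\PP_d$. For each marked point $p_i\in\R\PP^2$, we fix a lift $\wt{p}_i\in S^2$.

\subsection{Cutting cycles}
\label{cut_subs}

Let $Z$ be an $m$-cycle with $m\ge1$. Choose a lift to~$S_d$ of each $m$-simplex of~$Z$. For an $(m-1)$-simplex~$\tau$ and a lift~$\wt\tau$ of it, let $c(\tau)\in\Z_2$ be the parity of the number of chosen lifts containing~$\wt\tau$. Since $\tau$ lies in an even number of $m$-simplices of~$Z$, this does not depend on~$\wt\tau$. We call $\sum_{\tau}c(\tau)\tau$ the \textsf{cut} of~$Z$ determined by the chosen lifts.

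\begin{lmm}\label{cut_lmm}
A cut of an essential $m$-cycle is an essential $(m-1)$-cycle.
\end{lmm}

\begin{proof}
The transfer and the projection form an exact sequence of chain complexes
$$0\longrightarrow C_*(\R\PP_d)\longrightarrow C_*(S_d)\longrightarrow C_*(\R\PP_d)\longrightarrow0.$$
The boundary of the sum of the chosen lifts is the transfer of the cut. The cut is therefore a cycle representing the image of~$[Z]$ under the connecting homomorphism. This homomorphism is injective, because $H_m(S_d;\Z_2)\to H_m(\R\PP_d;\Z_2)$ vanishes for $m\ge1$.
\end{proof}

Let $H_i\subset\R\PP_d$ be the hyperplane of curves through~$p_i$, and suppose that $\dim(Z\cap H_i)<m$. We can then lift each open $m$-simplex of~$Z$ by the condition $f(\wt{p}_i)>0$. Denote the resulting cut by~$Z\cdot H_i$. It is contained in $Z\cap H_i$. It equals $Z\cap H_i$ near any point at which $Z$ is a submanifold transverse to~$H_i$, since the lifts on the two sides of~$H_i$ are opposite there.

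\subsection{Signs of equations}
\label{sign_subs}

Fix $k\ge0$ and distinct points $p_j\in\R\PP^2$ indexed by an ordered set~$F$ with $|F|=k+4$. Let $U\subset\R E_d^k$ be the set of curves that pass through these points and are smooth at them. Let $\wt{U}\subset S_d$ be its preimage.

\begin{prp}\label{sign_prp}
There is a function $s\colon\wt{U}\to\{\pm1\}$ with $s(-f)=-s(f)$ and the following properties.
\begin{enumerate}[label=(\arabic*),leftmargin=*]

\item\label{const_it} It is constant along every semialgebraic path in~$\wt{U}$.

\item\label{four_it} Let $f_t',f_t''\in S_d$, $|t|\le\epsilon$, be paths of equations of integral $k$-nodal curves through all the points, lying in~$\wt{U}$ for $t\neq0$. Suppose $f_0'=f_0''$ has a node with two real branches at~$p_j$ and is smooth at the other points. Suppose also that $p_j$ stays on the first branch along~$f_t'$ and on the second along~$f_t''$, while in each case the other branch crosses~$p_j$ at $t=0$. Then
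$$s(f_{-\epsilon}')\,s(f_{\epsilon}')\,s(f_{-\epsilon}'')\,s(f_{\epsilon}'')=1.$$

\end{enumerate}
\end{prp}

We first describe the ingredients of~$s$. A \textsf{sign function} for a finite collection~$\gamma$ of loops in~$S^2$ is a function $\sigma\colon S^2-\gamma\to\{\pm1\}$ such that $\sigma(x)=\sigma(y)$ if and only if a path from~$x$ to~$y$ has even intersection number with~$\gamma$. Every~$\gamma$ has exactly two sign functions, $\pm\sigma$. A sign function is carried along any homotopy of~$\gamma$. Its value at a point stays constant as long as the loops avoid that point, and changes when one branch crosses it.

Let $f\in\wt{U}$. We call the components of the real locus of the normalization of $\{f=0\}$ the \textsf{circles} of~$f$. Each circle~$O$ is a loop in~$\R\PP^2$; it is \textsf{even} if this loop is contractible and \textsf{odd} otherwise. Its pullback~$\wt{O}$ to~$S^2$ consists of two loops in the first case and of one in the second. Every smooth real point of the curve lies on exactly one circle, and $f$ changes sign across the curve there. Thus $\sgn f$ agrees, where $f\neq0$, with a sign function for the collection of all~$\wt{O}$.

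Any two odd circles intersect, and a point with $b$~branches lowers the genus by at least~$\binom{b}{2}$. The number~$\kappa$ of odd circles therefore satisfies $\binom{\kappa}{2}\le k$. Since $(\kappa-2)(\kappa-3)\ge0$,
\begin{equation}\label{kappa_e}
2\kappa\le\binom{\kappa}{2}+3<|F|.
\end{equation}

Let $\lambda$ be any map from~$F$ to the set of circles. With respect to~$\lambda$, we call
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item a circle~$O$ \textsf{anchored} if it is even or $|\lambda^{-1}(O)|\ge2$, and \textsf{free} otherwise;
\item an index $j\in F$ \textsf{spare} if the circle~$\lambda(j)$ is even or $|\lambda^{-1}(\lambda(j))|\ge3$.
\end{enumerate}
By~\eqref{kappa_e}, a spare index exists. Let $j(\lambda)$ be the smallest one, and define
$$\chi_{\lambda}(j,O)=\begin{cases}1,&\text{if $j=j(\lambda)$ and $O$ is free with respect to $\lambda$};\\ 0,&\text{otherwise}.\end{cases}$$
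The circle of a spare index is anchored, and so $\chi_{\lambda}(j,\lambda(j))=0$. We write $\lambda[j,O]$ for the map obtained from~$\lambda$ by changing its value at~$j$ to~$O$.

From now on, $\lambda(j)$ is the circle through~$p_j$. Each anchored circle~$O$ has a distinguished sign function~$\sigma_O$ for~$\wt{O}$.
\begin{enumerate}[label=$\bullet$,leftmargin=*]

\item If $O$ is even, let $\rho$ be a sign function for one of its two lifts and $\sigma_O(x)=\rho(x)\rho(-x)$. This depends on neither choice.

\item If $O$ is odd, let $a<b$ be the two smallest elements of~$\lambda^{-1}(O)$. Exactly one of the two arcs of~$O$ from~$p_a$ to~$p_b$ lifts to a path from~$\wt{p}_a$ to~$\wt{p}_b$. This arc orients~$O$ and~$\wt{O}$. For $x\in S^2-\wt{O}$, let $w(x)$ be the winding number of~$\wt{O}$ around the axis directed by~$x$. It is odd, because the antipodal map rotates the loop~$\wt{O}$ by half a turn. We set
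$$\sigma_O(x)=(-1)^{(w(x)-1)/2}.$$
The antipodal map preserves the oriented loop~$\wt{O}$ and reverses the orientation of~$S^2$. Hence $w(x)-w(y)$ is, up to sign, twice the intersection number of~$\wt{O}$ with a path from~$y$ to~$x$. Thus $\sigma_O$ is a sign function.

\end{enumerate}
In both cases, $\sigma_O$ is carried along any homotopy of~$O$ in which its marked points move continuously on~$O$, stay distinct, and keep their images.

\begin{proof}[Proof of Proposition~\ref{sign_prp}]
The product of $\sgn f$ with the functions~$\sigma_O$ of all anchored circles extends to a sign function~$\sigma_f$ for the pullbacks of the free circles. It is defined at~$\wt{p}_{j(\lambda)}$, because the only circle through~$p_{j(\lambda)}$ is anchored. Let
$$\mathcal E=\big\{(j,O)\colon O\neq\lambda(j),~\chi_{\lambda[j,O]}\big(j,\lambda(j)\big)=1\big\}.$$
If $(j,O)\in\mathcal E$, then $j$ is spare with respect to~$\lambda[j,O]$, and so $O$ is anchored with respect to~$\lambda$. Moreover, $O$ does not pass through~$p_j$. We can thus define
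\begin{equation}\label{s_e}
s(f)=\sigma_f\big(\wt{p}_{j(\lambda)}\big)\prod_{(j,O)\in\mathcal E}\sigma_O(\wt{p}_j).
\end{equation}
Replacing $f$ by~$-f$ changes the first factor only.

A semialgebraic path in~$U$ is a concatenation of finitely many arcs, each the image of a closed interval in the real locus of a smooth real algebraic curve~$T$ mapping to~$\PP_d$. One obtains~$T$ by normalizing the Zariski closure of the arc. After removing finitely many points outside the interval, $T$ maps to~$E_d^k$. The normalization of the induced family is real, and it is smooth over~$T$ by~\ref{S3}. Over the interval, its real locus is therefore a trivial bundle of circles, and the circles vary by a homotopy. The preimages of the smooth points~$p_j$ vary continuously, and no other branch meets these points. Thus $\lambda$, $\mathcal E$, and all factors in~\eqref{s_e} are constant. This proves~\ref{const_it}.

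In the setting of~\ref{four_it}, the circles vary by a homotopy along each of the two paths, including at $t=0$. Let $O'$ and~$O''$ be the circles containing the first and second branches at~$p_j$. They may coincide. The maps~$\lambda$ along the two paths are constant; we denote them by~$\lambda'$ and~$\lambda''$. Thus,
$$\lambda'(j)=O',\qquad \lambda''=\lambda'[j,O''],\qquad \lambda'=\lambda''[j,O'].$$
Along~$f_t'$, all sign functions in~\eqref{s_e} are carried by the homotopy, and the only event is that $O''$ crosses~$p_j$. The first factor in~\eqref{s_e} then changes if and only if $\chi_{\lambda'}(j,O'')=1$. The product changes if and only if $(j,O'')\in\mathcal E$, which is equivalent to $\chi_{\lambda''}(j,O')=1$. Therefore,
$$s(f_{-\epsilon}')\,s(f_{\epsilon}')=(-1)^{\chi_{\lambda'}(j,O'')+\chi_{\lambda''}(j,O')}.$$
The right-hand side is symmetric in the two branches. It thus also equals $s(f_{-\epsilon}'')s(f_{\epsilon}'')$.
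\end{proof}

\subsection{Creating nodes}
\label{nodes_subs}

\begin{proof}[Proof of Proposition~\ref{cycle_prp}]
Let $m_k=k(k+7)/2$ and $F_k=\{m_k+1,\ldots,m_{k+1}\}$, so that $|F_k|=k+4$. Since $\delta\le d-3$,
$$\delta+m_{\delta}\le\frac{(d-3)(d+6)}{2}=N_d-9.$$
In particular, $\bp$ has more than~$m_{\delta}$ points. Define
$$X_{k,i}=\R\big(\ov{V_d^k}\cap\Lambda_d(p_1,\ldots,p_i)\big).$$
By Lemma~\ref{gen_lmm}\ref{dim_it}, $\dim X_{k,i}\le N_d-k-i$. Call the pair $(k,i)$ \textsf{good} if $X_{k,i}$ contains an essential cycle of dimension $N_d-k-i$. The pair $(0,0)$ is good. If $(k,i)$ is good and $k+i<N_d$, then $(k,i+1)$ is good, by Lemma~\ref{cut_lmm} applied to the cut by~$H_{i+1}$. It is therefore enough to show, for $k<\delta$, that $(k+1,m_{k+1})$ is good if $(k,m_k)$ is good.

Let $Z\subset X_{k,m_k}$ be an essential cycle of dimension $N_d-k-m_k$. Cutting it successively by the hyperplanes~$H_j$ with $j\in F_k$, we obtain an essential cycle
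$$Z'\subset X_{k,m_{k+1}}\qquad\text{of dimension}\quad \mu=N_d-k-m_{k+1}\ge1.$$
Let $U$ and~$s$ be as in Section~\ref{sign_subs} with $F=F_k$. We use a triangulation compatible with all the semialgebraic sets below. By Lemma~\ref{gen_lmm}\ref{dim_it}, $\dim(Z'-U)<\mu$. Each open $\mu$-simplex of~$Z'$ thus lies in~$U$. By Proposition~\ref{sign_prp}\ref{const_it}, it has a unique lift on which $s=1$. These lifts determine an essential cut of dimension $\mu-1$. We show that this cut lies in~$\ov{V_d^{k+1}}$, which completes the inductive step.

Let $\tau$ be an open $(\mu-1)$-simplex of~$Z'$ outside of~$\ov{V_d^{k+1}}$. By Lemma~\ref{gen_lmm}\ref{dim_it},
$$\dim\big(R_d\cap Z'\big)\le N_d-(d-1)-m_{k+1}\le\mu-2.$$
Thus $\tau\subset E_d^k$ by~\eqref{closure_e}. There are two cases.

Suppose first that $\tau\subset U$. By Proposition~\ref{sign_prp}\ref{const_it}, the chosen lifts of all $\mu$-simplices adjacent to~$\tau$ contain the lift of~$\tau$ on which $s=1$. Their number is even, and so $c(\tau)=0$.

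Suppose instead that the curves in~$\tau$ are singular at~$p_j$ for some $j\in F_k$. By~\ref{S2} and Lemma~\ref{gen_lmm}\ref{dim_it}, those that are not nodal, or are singular at another~$p_i$ with $i\le m_{k+1}$, form a set of dimension at most $\mu-2$. Choose $C\in\tau$ outside of this set. By Lemma~\ref{gen_lmm}\ref{sm_it} applied to $p_1,\ldots,p_{m_k}$, the set~$X_{k,m_k}$ is a manifold of dimension $N_d-k-m_k$ near~$C$. Since $Z$ is a cycle of this dimension and contains~$C$,
\begin{equation}\label{local_e}
Z=X_{k,m_k}\qquad\text{near}~C.
\end{equation}

Let $M$ be the set of real curves near~$C$ that pass through $p_1,\ldots,p_{m_{k+1}}$ and satisfy $\phi_x=0$ for all nodes $x\neq p_j$ of~$C$. By Lemma~\ref{gen_lmm}\ref{nd_it}, $M$ is a manifold of dimension $\mu+1$. The Morse lemma with parameters provides real coordinates $(u,v)$ near~$p_j$, depending analytically on~$f$, in which
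$$f=Q(u,v)+\phi_{p_j}(f),\qquad\text{where}\quad Q=uv\quad\text{or}\quad Q=\pm(u^2+v^2).$$
Let $(\alpha(f),\beta(f))$ be the coordinates of~$p_j$. This pair is related to~$\nd f(p_j)$ by an invertible matrix. By Lemma~\ref{gen_lmm}\ref{nd_it}, it thus extends to a coordinate system on~$M$. Since $f(p_j)=0$ on~$M$,
$$X_{k,m_{k+1}}=\big\{Q(\alpha,\beta)=0\big\}\subset M\qquad\text{near}~C.$$
This set contains a $\mu$-simplex adjacent to~$C$, and so $Q=uv$. It therefore consists of four half-sheets meeting along $\{\alpha=\beta=0\}$, and the latter coincides with~$\tau$ near~$C$.

The curves in the open half-sheets are nodal and are smooth at $p_1,\ldots,p_{m_{k+1}}$. By Lemma~\ref{gen_lmm}\ref{sm_it}, the successive cuts by the hyperplanes~$H_i$ with $i\in F_k$ are transverse there. Along with~\eqref{local_e}, this implies that all four half-sheets belong to~$Z'$. The $\alpha$- and $\beta$-axes of~$M$ lift to paths as in Proposition~\ref{sign_prp}\ref{four_it}. Near a fixed equation of~$C$, the function~$s$ thus equals~1 on an even number of the half-sheets. Hence $c(\tau)=0$ in this case as well.

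This establishes the first claim of the proposition. If $r=0$, Lemma~\ref{gen_lmm}\ref{dim_it} shows that $\Lambda_d(\bp)$ is disjoint from $\ov{V_d^{\delta}}-V_d^{\delta}$. The second claim then follows from~\eqref{closure_e}.
\end{proof}

\section{Raising the degree}
\label{glue_sec}

Let $g$, $n$, and $e$ be as in Theorem~\ref{R_thm}, with $d>e$. Define
$$d'=d-e\qquad\text{and}\qquad\delta=g_d-g=N_d-n.$$
Let $Y\subset\PP_d$ be the set of unions $C_1\cup C_2$ of an integral curve~$C_1$ of degree~$e$ and genus~$g$ with an integral curve~$C_2$ of degree~$d'$ and genus~0. These unions are reduced, since $g\ge1$. By~\eqref{few_e} and Proposition~\ref{cycle_prp}, a real curve~$C_1$ passes through any generic $3e-1+g$ real points. By Theorem~\ref{W_thm}, at least~$W_{d'}$ real curves~$C_2$ pass through any generic $3d'-1$ real points.

\begin{lmm}\label{glue_lmm}
The dimension of~$Y$ is $n-1$, and its non-nodal elements form a set of smaller dimension. A nodal element $C_1\cup C_2$ of~$Y$ has $\delta+1$ nodes. If $x\in C_1\cap C_2$, every sufficiently close curve with $\phi_x\neq0$ and $\phi_y=0$ for all other nodes~$y$ is integral and nodal of genus~$g$.
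\end{lmm}

\begin{proof}
By~\ref{S2}, the pairs $(C_1,C_2)$ form a variety of pure dimension $(3e-1+g)+(3d'-1)=n-1$ in which pairs of nodal curves are dense. A general projective transformation makes~$C_2$ transverse to~$C_1$. This gives the first two claims. The number of nodes is
$$(g_e-g)+g_{d'}+ed'=g_d-g+1.$$
By the compactness of the spaces $\PP_j\times\PP_{d-j}$ and unique factorization, a reducible curve near $C_1\cup C_2$ is a union of curves near~$C_1$ and~$C_2$. These meet near~$x$, and so $\phi_x=0$ for such a curve. The last claim now follows from~\ref{S1}.
\end{proof}

\subsection{Gluing at a marked point}
\label{marked_subs}

\begin{proof}[Proof of Theorem~\ref{R_thm}\ref{many_it}]
Split the points $p_2,\ldots,p_{n-2}$ into sets~$A$ and~$B$ with
$$|A|=3e-2+g\qquad\text{and}\qquad|B|=3d'-2.$$
Choose a real curve~$C_1$ through $A\cup\{p_1\}$ and a real curve~$C_2$ through $B\cup\{p_1\}$ as above. Their union $C\in Y$ passes through $n-2$ generic points and is singular at~$p_1$. By Lemmas~\ref{gen_lmm}\ref{dim_it} and~\ref{glue_lmm}, it is nodal and is smooth at the other points. In particular, $C$ determines the splitting. We thus obtain $\binom{n-3}{3d'-2}W_{d'}$ distinct real curves~$C$.

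Fix one of them. The functions listed in Lemma~\ref{gen_lmm}\ref{nd_it} number $\delta+(n-2)+2=N_d$, and so they are local coordinates on~$\PP_d$. The nearby real curves that pass through~$\bp$ and keep the $\delta$~nodes other than~$p_1$ are therefore parametrized by the small real covectors $\xi=\nd f(p_1)$. In an affine chart centered at~$p_1$, their equations are
$$f_{\xi}(z)=\xi(z)+Q_{\xi}(z)+O(|z|^3).$$
Here $Q_{\xi}$ is a quadratic form, and $Q_0$ vanishes on the two real tangent lines of~$C$ at~$p_1$. The function
\begin{equation}\label{rescale_e}
t^{-2}f_{t\eta}(tz)=\eta(z)+Q_0(z)+O(t)
\end{equation}
extends analytically across $t=0$.

Let $v,w\in\R^2$ be independent vectors such that $Q_0$ is nonzero on each of $v$, $w$, and~$v-w$. At $t=0$, the vanishing of~\eqref{rescale_e} at $z=v$ and $z=w$ is a nondegenerate linear system for~$\eta$. By the implicit function theorem, its solution extends to a real solution~$\eta(t)$ for small~$t$. The curve $\{f_{t\eta(t)}=0\}$ passes through~$\bp$, $tv$, and~$tw$.

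The conic $\eta(0)+Q_0=0$ contains $0$, $v$, and~$w$. If it were singular, it would consist of two lines parallel to the tangent lines of~$C$. One of these would contain two of the three points, contrary to the choice of~$v$ and~$w$. The critical value of~\eqref{rescale_e} is thus nonzero at $t=0$, and so $\phi_{p_1}(f_{t\eta(t)})\neq0$ for small $t\neq0$. By Lemma~\ref{glue_lmm}, the curve $\{f_{t\eta(t)}=0\}$ is integral and nodal of genus~$g$.

The conditions on $(v,w)$ hold for all of the finitely many chosen curves~$C$ on some closed ball in $\R^2\times\R^2$. Fix $t\neq0$ sufficiently small for this ball. For each $(v,w)$ in its interior, we obtain a curve through $(\bp,tv,tw)$ near each~$C$. These curves are distinct, since the curves~$C$ are.
\end{proof}

\subsection{Gluing at an unmarked point}
\label{unmarked_subs}

\begin{proof}[Proof of Theorem~\ref{R_thm}\ref{one_it}]
Let $\bp$ be a generic $(n-1)$-tuple of real points. Lemma~\ref{meet_lmm} below provides a curve $C_1\cup C_2\in Y$ through~$\bp$ with real components and a real point $x\in C_1\cap C_2$. By Lemmas~\ref{gen_lmm}\ref{dim_it} and~\ref{glue_lmm}, this curve is nodal and is smooth at all points of~$\bp$. By Lemma~\ref{gen_lmm}\ref{sm_it}, the $\delta+1$ functions~$\phi_y$ and the $n-1$ functions~$f(p_i)$ are local coordinates on~$\PP_d$. Consider the curve for which $\phi_x$ is small, real, and nonzero, while all other coordinates vanish. Its conjugate has the same coordinates, and so it is real. It passes through~$\bp$ and is integral and nodal of genus~$g$ by Lemma~\ref{glue_lmm}.
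\end{proof}

\begin{lmm}\label{meet_lmm}
If $d$ or $e$ is even, every generic $(n-1)$-tuple of real points lies on a curve $C_1\cup C_2\in Y$ whose components are real and have a common real point.
\end{lmm}

\begin{proof}
If $e$ is odd, then $d'$ is odd as well. We take a real curve~$C_1$ through $3e-1+g$ of the points and a real curve~$C_2$ through the remaining $3d'-1$. Their intersection is a conjugation-invariant cycle of odd degree and so contains a real point.

Suppose $e$ is even. Split the points into a set~$A$ of size $3e-2+g$, a set~$B$ of size $3d'-3$, and three points $q_1,q_2,q_3$. Let $k=g_e-g$. By~\eqref{few_e} and Proposition~\ref{cycle_prp} with $r=1$, the real locus of $\ov{V_e^k}\cap\Lambda_e(A)$ contains a loop that is not contractible in~$\R\PP_e$. It lifts to a path $f_t\in S_e$, $t\in[0,1]$, with $f_1=-f_0$.

Since $e$ is even, the restriction of~$f_t$ to~$S^2$ descends to a function on~$\R\PP^2$. The median of the three numbers $f_t(q_1),f_t(q_2),f_t(q_3)$ is continuous in~$t$ and has opposite values at $t=0$ and $t=1$. It therefore vanishes for some~$t$. By Lemma~\ref{gen_lmm}\ref{dim_it}, no element of~$\ov{V_e^k}$ passes through~$A$ and two of the points~$q_i$. After relabeling, we thus have
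$$f_t(q_1)=0,\qquad f_t(q_2)<0<f_t(q_3).$$
The curve $C_1=\{f_t=0\}$ passes through the $N_e-k$ generic points $A\cup\{q_1\}$. By Lemma~\ref{gen_lmm}\ref{dim_it} and~\eqref{closure_e}, it lies in~$V_e^k$ and is integral of genus~$g$.

Let $C_2$ be a real rational curve of degree~$d'$ through $B\cup\{q_2,q_3\}$. It is smooth at~$q_2$ and~$q_3$ by Lemma~\ref{gen_lmm}\ref{dim_it}. These points therefore lift to the real locus of its normalization, which is a single circle. The function~$f_t$ takes both signs on this circle and so vanishes somewhere on it. This gives a real point of $C_1\cap C_2$.
\end{proof}

\end{document}
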